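\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Strong matrix models for quantum permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $N$ large the quantum permutation group $S_N^+$ has a strongly convergent matrix model: there are finite dimensional magic unitaries at which every polynomial has asymptotically the same trace and the same operator norm as in the regular representation. The models are obtained by shuffling alternately the rows and the columns of a square, with free projections as coefficients. The result extends to $O_N^+$, to $U_N^+$ and to free wreath products. In particular the reduced $C^*$-algebras of these quantum groups are MF.
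\end{abstract}
\maketitle

\section*{Introduction}

A magic unitary is a square matrix of projections, with sum $1$ on each row and each column. The universal one of size $N$ generates Wang's algebra $A(X_N)$, which describes the quantum permutation group $S_N^+$. See \cite{wa}.

Banica and Bichon observe in \cite{bb} that for $N\geq4$ the character of $S_N^+$ is a free Poisson variable, and ask for a matrix model explaining this. At $N=4$ an answer is given by the Pauli model \cite{bc}. At $N\geq5$ the algebra is not amenable, and a model computing the Haar functional has to be asymptotic.

There are two levels of approximation. The first is convergence of traces. This is known for $O_N^+,U_N^+,S_N^+$, as a consequence of the topological generation theorems in \cite{ch}, \cite{bcv}, \cite{bcf}. See also \cite{bn}, \cite{behy}. Such models may contain the counit as a summand, so they give no upper bounds for norms or spectra.

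The second level is strong convergence, where operator norms have to converge too. For free groups this is the theorem of Haagerup and Thorbj\o rnsen \cite{ht}. It has since been obtained for limit groups, for right-angled Artin groups and for various amalgams (\cite{lm}, \cite{mt}, \cite{gkmp}), and for $q$-Gaussian algebras with $q$ small (\cite{cc}). To our knowledge no such result was available for a non-amenable $S_N^+$ or $O_N^+$, even with matrices satisfying the relations only approximately. We prove the following.

\medskip
\noindent{\bf Theorem.} {\em There is $N_0$ such that for any $N\geq N_0$ one can find $N\times N$ magic unitaries $U_m$, with entries in matrix algebras, satisfying
$$\operatorname{tr}\,x(U_m)\to\int_{S_N^+}x,\qquad \|x(U_m)\|\to\|x\|_{C_r(S_N^+)}$$
for any noncommutative polynomial $x$. The analogous statements hold for $O_N^+$ and $U_N^+$.}
\medskip

The theorem comes from a formula expressing the norm of $C_r(S_N^+)$ in terms of free products. Arrange the $N$ points in a square. Rotating the rows freely gives a magic unitary $v$ over a free product of finite cyclic groups, and the columns give another one, $v'$. We show that the products $v'v\cdots v'v$ of independent copies converge strongly to $S_N^+$. This is a free version of the square lattice shuffle \cite{ha}.

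Passing to such products is the usual way of recovering the Haar functional (\cite{bfs}, \cite{bcv}). What is new here is the control of norms, which takes two steps. First, the shuffle makes any vector of the $k$-th irreducible corepresentation exponentially small in Pisier's $OH$ norm. This is proved by induction on $k$, by comparing the noncrossing partitions which describe cancellation in the two free products. Second, this decay improves itself, until the reduced norm is reached.

Several tools are borrowed. The splitting of words into creation and annihilation parts is the one in \cite{bu}, \cite{rx}. The second step uses the spectral radius argument of \cite{chh}, in an interpolated form related to \cite{sw}. Rapid decay is applied to strong convergence in \cite{lm}.

Our $N_0$ is very large, $2^{10^6}$ being an admissible value. The problem remains open for $5\leq N<N_0$.

Sections 1 and 2 contain the definitions and the statement of the main estimate. In 3 we introduce the partitions, and in 4 and 5 we prove the estimate. The norm formula is obtained in 6, and the matrix models in 7.

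\section{Formalism}

Tensor products of $C^*$-algebras are minimal, and $Z^t=(Z_{ji})$ is the transpose of a matrix of operators. For a magic unitary $z$ we denote by $z^{\otimes k}$ the matrix with entries $z_{i_1j_1}\cdots z_{i_kj_k}$. Both $z^{\otimes k}$ and its transpose are unitaries.

Let $A$ be the dense Hopf $*$-algebra of $A(X_N)$, generated by the universal magic unitary $u$. We write $h$ for the Haar trace, $\|x\|_2=h(x^*x)^{1/2}$, and $\|x\|_r$ for the norm in the GNS representation. The same notation is used for other $*$-algebras given with a trace.

\begin{defi}
A sequence of unital $*$-morphisms $\rho_m$ from $(B,\tau)$ to tracial $C^*$-algebras $(C_m,\tau_m)$ converges strongly if
$$\tau_m(\rho_m(x))\to\tau(x),\qquad\|\rho_m(x)\|\to\|x\|_r$$
for any $x\in B$. It is a strong matrix model if the $C_m$ are matrix algebras.
\end{defi}

Put $V=\C^N$. Let $H_k\subset V^{\otimes k}$ be the space of functions $\xi(i_1,\ldots,i_k)$ which vanish when two adjacent variables are equal, and have sum zero in each variable. Let $\Pi_k$ be the projection onto it. We have $H_{a+j+b}\subset V^{\otimes a}\otimes H_j\otimes V^{\otimes b}$.

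We use the following known facts, for $N\geq8$.

\smallskip
(F1) The restrictions of $u^{\otimes k}$ to $H_k$, with $k\geq0$, form a complete list of inequivalent irreducible corepresentations of $A$ (\cite{ba2}). Thus $A=\bigoplus A_k$, where $A_k$ is the space of coefficients of $H_k$. This grading of the vector space $A$ defines the degree.

(F2) There is a polynomial $p$ such that $\|x\|_r\leq p(k)\|x\|_2$ for $x\in A_k$. The reduced algebra $C_r(S_N^+)$ is simple, with a unique tracial state (\cite{br}).

(F3) If a family of matrices converges strongly, and we add to it independent Haar unitary matrices, the new family almost surely converges strongly, to the old limit together with free Haar unitaries (\cite{cm}). In particular, free products of finite groups have strong matrix models.

(F4) Let $C$ be an exact $C^*$-algebra, and let $\rho_m,\rho$ be representations of $A$. If $\limsup\|\rho_m(x)\|\leq\|\rho(x)\|$ for all $x$, the same holds for $\rho_m\otimes\id_C$ and $\rho\otimes\id_C$. Tensor products of reduced algebras of virtually free groups are exact. See \cite{bo}.
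\smallskip

We construct now the shuffle. Let $n=\lceil\sqrt N\rceil$, which we assume to be large. Since $n^2-N\leq2n$, we can remove points from two cyclic diagonals of the $n\times n$ square so that $N$ points are left. We take these as basis of $V$. Each row and each column has between $n-2$ and $n$ points, and we identify it with a cyclic group.

The normalised characters of the rows form an orthonormal basis of $V$, whose elements are called letters. Let $\Gamma$ be the free product of the duals of the rows. A letter $y$ defines an element $g_y\in\Gamma$, equal to $1$ if the character is trivial. We set
$$v=\sum_y|y\rangle\langle y|\otimes\lambda(g_y)\in M_N(C_r^*(\Gamma)).$$

This is a block diagonal magic unitary, with circulant blocks. In the same way the columns give letters $y'$, a group $\Gamma'$ and a magic unitary $v'$. A row meets a column in at most one point, so
\begin{equation}\label{unb}
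|\langle y,y'\rangle|\leq\frac1{n-2}.
\end{equation}

From now on, when copies of $v,v'$ are multiplied, the entries of each copy are placed in a new tensor factor. Such products are magic unitaries.

\begin{defi}
Let $w=v'v$. The shuffle of order $m$ is the product $w_m$ of $m$ copies of $w$. The corresponding morphism is denoted
$$\rho_m:A\to C_m=\big(C_r^*(\Gamma')\otimes C_r^*(\Gamma)\big)^{\otimes m}.$$
\end{defi}

\section{Operator vectors}

Let $H$ be a finite dimensional Hilbert space, and $B$ a $C^*$-algebra. A vector $\zeta=(\zeta_a)\in H\otimes B$ has a row norm, a column norm and an $OH$ norm:
$$\|\zeta\|_R^2=\Big\|\sum\zeta_a\zeta_a^*\Big\|,\qquad\|\zeta\|_C^2=\Big\|\sum\zeta_a^*\zeta_a\Big\|,\qquad|\zeta|^2=\Big\|\sum\zeta_a\otimes\overline{\zeta_a}\Big\|.$$

Here the bar refers to the conjugate algebra. Pisier's theorem \cite{pi} states that for $B=B(\mathcal H)$ the third norm is the complex interpolation norm of parameter $1/2$ between the first two. In particular, for any state $\varphi$ we have
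\begin{equation}\label{oh}
\|(\varphi(\zeta_a))_a\|\leq|\zeta|\leq\|\zeta\|_R^{1/2}\|\zeta\|_C^{1/2}.
\end{equation}

A matrix $Z$ over another algebra $C$ maps $\zeta$ to a vector $Z\zeta\in H\otimes C\otimes B$. For a magic unitary $z$ and $H=V^{\otimes k}$ we abbreviate $z^{\otimes k}\zeta$ as $z\zeta$.

\begin{lemm}
Let $z$ be a magic unitary.

(i) $|Z\zeta|\leq\max(\|Z\|,\|Z^t\|)\,|\zeta|$. In particular, neither $z$ nor a scalar contraction can increase the $OH$ norm.

(ii) Let $I_1,\ldots,I_s$ be disjoint intervals of $\{1,\ldots,k\}$, let $\xi_i\in V^{\otimes I_i}$ be scalar vectors, and let $\eta$ be an operator vector on the remaining positions. Then
$$|z(\xi_1\otimes\cdots\otimes\xi_s\otimes\eta)|\leq|z\xi_1|\cdots|z\xi_s|\,|\eta|.$$
\end{lemm}

\begin{proof}
(i) We interpolate between $\|Z\zeta\|_C\leq\|Z\|\|\zeta\|_C$ and $\|Z\zeta\|_R\leq\|Z^t\|\|\zeta\|_R$.

(ii) The elements $\tilde z_{bc}=\sum_az_{ab}\otimes\overline{z_{ac}}$ form a magic unitary. The square of the left term is the norm of
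$$\sum_{b,c}Z_{bc}\otimes\eta_b\otimes\overline{\eta_c}.$$

Here $Z_{bc}$ is an ordered product, with a factor $\tilde z_{b_jc_j}$ for each remaining position $j$, and a factor $\sum_a(z\xi_i)_a\otimes\overline{(z\xi_i)_a}$ for each interval. Thus $Z$ and $Z^t$ have norm at most $K=\prod|z\xi_i|^2$. The bilinear map $(\eta,\eta')\mapsto\sum Z_{bc}\otimes\eta_b\otimes\eta'_c$ is then bounded by $K$ for the pairs of norms $(R,C)$ and $(C,R)$, and we interpolate.
\end{proof}

Call $\zeta$ admissible if $\zeta=z\xi$, with $z$ a magic unitary and $\xi\in H_k$ a scalar unit vector. For any splitting $k=p+q$ we can view $\zeta$ as an $N^p\times N^q$ matrix of operators. This matrix is $z^{\otimes p}\,\xi\,(z^{\otimes q})^t$, so it is a contraction. In particular $\|\zeta\|_R,\|\zeta\|_C,|\zeta|\leq1$.

\begin{defi}
The dispersion numbers of the shuffle are
$$\beta_k(m)=\sup\big\{|w_m\xi|:\xi\in H_k,\ \|\xi\|=1\big\},\qquad\beta_k=\lim_{m\to\infty}\beta_k(m).$$
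\end{defi}

The limit exists, because $\beta_k(m)$ decreases with $m$. Our main estimate is as follows.

\begin{theo}
For $N$ large enough we have $\beta_k<n^{4-k/100}$ for all $k\geq0$.
\end{theo}

\section{Patterns}

Words of $k$ letters form an orthonormal basis of $V^{\otimes k}$, and $v^{\otimes k}$ multiplies a word by its value in $\Gamma$. We compute this value by reading the word from the left, and keeping a stack of blocks of positions. A new letter joins the top block if it belongs to the same row. Otherwise it starts a new block, on top of the stack. In both cases, if the value of the top block is now $1$, this block is removed, and called closed. The blocks left at the end are called open.

\begin{defi}
The pattern of a word is the resulting partition $\pi$ of $\{1,\ldots,k\}$, with blocks marked open or closed. We denote by $t(\pi)$ the number of open blocks, and by $Q_\pi$ the projection onto the span of words of pattern $\pi$.
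\end{defi}

There are at most $4^k$ patterns, all noncrossing. The open blocks give the syllables of the value, so $t(\pi)$ is its length in the free product. The hull of a closed block, meaning the smallest interval containing it, is a union of closed blocks. The corresponding objects for columns are denoted $\pi',Q'_{\pi'}$.

The past affects the algorithm only through the stack. This gives two factorisations.

\smallskip
(P1) Assume that $p+1$ is the first position of an open block, other than the first open block. Then
$$Q_\pi=\sum_rQ^1_r\otimes Q^2_r,$$
with $r$ ranging over rows. Here $Q_r^1$ selects the words on $\{1,\ldots,p\}$ having the restricted pattern and last syllable in $r$, and $Q_r^2$ selects the words on $\{p+1,\ldots,k\}$ having the restricted pattern and first syllable not in $r$.

(P2) Assume that $I_1,\ldots,I_s$ are disjoint hulls of closed blocks. Then $Q_\pi$ is a sum of at most $n^s$ projections
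$$Q_{I_1}\otimes\cdots\otimes Q_{I_s}\otimes Q_{out},$$
where each $Q_{I_i}$ selects words of value $1$. Indeed, it is enough to specify the row of the top block just before each $I_i$.
\smallskip

Let $Q_{\pi,g}\leq Q_\pi$ correspond to words of value $g$. A closed block of size $j$ can be filled in at most $n^j$ ways, and an open one, with value prescribed, in at most $n^{j-1}$ ways. So $Q_{\pi,g}$ has rank at most $n^{k-t(\pi)}$, and \eqref{unb} gives
\begin{equation}\label{trace}
\Tr(Q'_{\pi',g'}Q_{\pi,g})\leq4^kn^{-t(\pi)-t(\pi')}.
\end{equation}

\section{Long words}

We show here that words with many syllables are dispersed by a single application of $w$.

Let $e_r$ be the projection of $\ell^2(\Gamma)$ onto elements whose first syllable is in the row $r$. For $g$ with last syllable in $r$ let $\ell_g=\lambda(g)(1-e_r)$ be the creation operator, and put $\ell_1=1$. The $\ell_g$ with $g$ of a given length have orthogonal ranges. We use the same notation for $\Gamma'$.

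For a reduced word $f=f_1\cdots f_t$ with $t\geq1$, sorting basis vectors by the number of syllables which cancel completely gives
\begin{equation}\label{fock}
\lambda(f)=\sum_{a=1}^t\ell_{f_1\cdots f_{a-1}}\,D_a(f_a)\,\ell^*_{(f_{a+1}\cdots f_t)^{-1}}.
\end{equation}

Here $D_1(f_1)=\lambda(f_1)$, and $D_a(f_a)=e_r\lambda(f_a)$ for $a\geq2$, where $r$ is the factor containing $f_a$.

For a matrix of operators $Z$ we set
$$\nu(Z)=\|Z\|^2\,\Big\|\sum_{i,j}Z_{ij}Z_{ij}^*\Big\|.$$

\begin{lemm}
Let $(Q_g)$ and $(Q'_f)$ be two families of mutually orthogonal scalar projections, indexed by the elements of length $t$ of $\Gamma$ and of length $t'$ of $\Gamma'$. Assume that $\Tr(Q_f'Q_g)\leq\delta$ for all $f,g$. Then
$$\sum_{f,g}Q'_fQ_g\otimes\lambda(f)\otimes\ell_g$$
is a sum of at most $\max(1,t'N)$ matrices $Z$ satisfying $\nu(Z)\leq N^{t'}\delta^2$.
\end{lemm}

\begin{proof}
We apply \eqref{fock}, and we fix $a$ and $f_a$. Write $f=\alpha f_a\gamma$ and $Q'_f=Q'_{\alpha\gamma}$, with $Q'_{\alpha\gamma}=0$ if this word is not reduced. If $t'=0$ we take $\alpha,\gamma$ empty. The resulting matrix $Z$ is obtained from an amplification of
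$$Z_0=\sum_{\alpha,\gamma,g}Q'_{\alpha\gamma}Q_g\otimes|\alpha,g\rangle\langle\gamma|$$
by multiplying all entries by the row $(\ell_\alpha D_a(f_a)\otimes\ell_g)_{\alpha,g}$ on the left, and by the column $(\ell_{\gamma^{-1}}^*\otimes1)_\gamma$ on the right. These are contractions, so $\nu(Z)\leq\nu(Z_0)$. Orthogonality gives
$$Z_0^*Z_0=\sum_{\gamma,g}Q_g\Big(\sum_\alpha Q'_{\alpha\gamma}\Big)Q_g\otimes|\gamma\rangle\langle\gamma|,$$
$$\sum_{i,j}(Z_0)_{ij}(Z_0)_{ij}^*=\sum_{\alpha,g}\Big(\sum_\gamma\Tr(Q'_{\alpha\gamma}Q_g)\Big)|\alpha,g\rangle\langle\alpha,g|.$$

There are at most $N^j$ elements of length $j$. So these two operators have norms at most $N^{|\alpha|}\delta$ and $N^{|\gamma|}\delta$, where the lengths satisfy $|\alpha|+|\gamma|\leq t'$.
\end{proof}

\begin{prop}
For any admissible $\zeta$ and any pattern $\pi$ we have
$$|v'vQ_\pi\zeta|\leq16^kn^{4-t(\pi)/4}.$$
The same holds with rows and columns exchanged.
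\end{prop}

\begin{proof}
We can assume $t=t(\pi)\geq2$. Apply (P1), with $k=p+q$ chosen so that each side has at least $(t-1)/2$ open blocks. If $g_1$ ends in $r$ and $g_2\neq1$ does not begin in $r$, then
$$\lambda(g_1g_2)=\ell_{g_1}\lambda(g_2)+\lambda(g_1)e_r\,\ell^*_{g_2^{-1}}.$$

Viewing vectors as $N^p\times N^q$ matrices, we get
$$v'vQ_\pi\zeta=\sum_r\big(S_r\,\zeta\,Y_r^t+X_r\,\zeta\,T_r^t\big).$$

Here $X_r=w^{\otimes p}(Q_r^1\otimes e_r)$ and $Y_r=w^{\otimes q}Q_r^2$ are contractions, as are their transposes, and
$$S_r=v'^{\otimes p}\sum_gQ^1_{r,g}\otimes\ell_g,\qquad T_r=v'^{\otimes q}\sum_gQ^2_{r,g}\otimes\ell^*_{g^{-1}},$$
where the index $g$ selects words of value $g$.

Expand $v'^{\otimes p}=\sum_{\pi',f}Q'_{\pi',f}\otimes\lambda(f)$. By \eqref{trace} and Lemma 4.1, applied for each $\pi'$, the matrix $S_r$ is a sum of at most $4^kkN$ matrices $Z$ with
$$\nu(Z)\leq16^kn^{-(t-1)}.$$

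Let $\theta=Z\zeta Y_r^t$. Its entries are $\sum_{a,b}Z_{ia}(Y_r)_{jb}\otimes\zeta_{ab}$, so $\|\theta\|_C\leq\|Z\|\|Y_r\|\|\zeta\|_C\leq\|Z\|$. Since the matrix $\zeta Y_r^t$ is a contraction, we also have $\theta\theta^*\leq ZZ^*$. Summing diagonal entries gives $\|\theta\|_R^2\leq\|\sum Z_{ij}Z_{ij}^*\|$. Thus \eqref{oh} yields
$$|\theta|\leq\nu(Z)^{1/4}\leq2^kn^{-(t-1)/4}.$$

For the other terms we take adjoints, which does not change the $OH$ norm. The adjoint is $(T_r^t)^*\zeta^*X_r^*$. The matrix $(T_r^t)^*$ has the same form as $S_r$, with projections conjugated and group elements inverted, so the same bounds apply.

The total is at most $2n\cdot4^kkN\cdot2^kn^{-(t-1)/4}\leq16^kn^{4-t/4}$.
\end{proof}

\section{Short words}

A pattern is called short if $t(\pi)<k/20$. In this section we fix a short row pattern $\pi$ and a short column pattern $\pi'$. We work mostly in the basis of $k$-tuples of points.

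For a block $b$ of $\pi$ we define a projection $E_b$ on $V^{\otimes b}$. Its range consists of the functions supported on tuples contained in a single row and, if $b$ is closed, invariant under simultaneous rotation along that row. With $E=\bigotimes E_b$ we have $Q_\pi\leq E$. In the same way we get $Q'_{\pi'}\leq E'=\bigotimes E'_b$.

Let $R$ be the projection imposing the following conditions: adjacent variables lying in a same block of $\pi'$ are distinct, and the sum is zero in each variable forming a closed singleton of $\pi'$. It factors over the blocks of $\pi'$, commutes with $E'$, and is the identity on $H_k$. We study the operator
$$M=RE'E.$$

The blocks of the join $\pi\vee\pi'$, in the lattice of all partitions, are called components. We have $M=\bigotimes M_c$, over the components $c$.

\begin{defi}
A common block is a set which is a closed block of both $\pi$ and $\pi'$. A defect is either a common block with one element, or a closed block of $\pi$ or of $\pi'$ which is not a whole component. The number of defects is denoted $d$.
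\end{defi}

The hull of a common block is a union of components, in which all blocks are closed. We write $M_I$ for the factor of $M$ corresponding to such a hull $I$.

\begin{lemm}
We have $\|M\|\leq(n-2)^{-d/8}$. If $I$ is the hull of a common block and contains $d_I$ defects, the trace norm of $M_I$ is at most $4^{|I|}n^{2d_I}$.
\end{lemm}

\begin{proof}
Fix a component $c$. Let $\Omega$ be the set of tuples on $c$ such that each block of $\pi$ lies in a single row, and define $\Omega'$ similarly, with $\pi'$ and columns.

Assume that $c$ contains at least two blocks of $\pi$, of which $a$ are closed. The rotations of these $a$ blocks act freely on $\Omega$, and $E_c$ averages over the orbits. Therefore $\|E'_cE_c\|^2$ is at most the largest proportion of an orbit lying in $\Omega'$. Now in a given orbit, a tuple belonging to $\Omega'$ is determined by its restriction to any one block of $\pi$. Indeed, the column of one point determines the rotation of its block, and $c$ is connected.

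So the proportion is at most $(n-2)^{-a}$ if some block of $\pi$ in $c$ is open, and at most $(n-2)^{1-a}$ otherwise. In both cases $\|M_c\|\leq(n-2)^{-a/4}$. The symmetric estimate holds for $\pi'$. Taking the geometric mean, we get a factor $(n-2)^{-1/8}$ for each defect of the second kind.

Assume now that $c$ is a common block. The ranges of $E_c,E_c'$ meet nonorthogonally only on the constant tuples, which form $\Omega\cap\Omega'$. There $E'_cE_c$ is row averaging followed by column averaging. Its matrix, from rows $r$ to columns $r'$, has entries $(|r||r'|)^{-1/2}$, except for zeros at the removed points. This is within $2/(n-2)$ of a matrix of rank one. So apart from the singular value $1$, coming from constant functions, all singular values are at most $2/(n-2)$.

It follows that $M_c$ has trace norm at most $4$. If $c$ is a singleton then $R$ removes the constants, and $\|M_c\|\leq2/(n-2)$. This proves the first assertion.

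Finally, let $c\subset I$ be a component which is not a common block, and let $j$ be the total number of its blocks in $\pi$ and $\pi'$. At most one of them is not a defect, so $j$ is at most twice the number of defects in $c$. The contraction $M_c$ has rank at most $|\Omega\cap\Omega'|\leq n^j$, and the second assertion follows.
\end{proof}

\begin{lemm}
Assume $M\neq0$. Then the hull of any common block contains a defect, and there are at least $3k/20-d$ common blocks. In particular $d\geq1$.
\end{lemm}

\begin{proof}
Two distinct points cannot share both their row and their column. So $M\neq0$ implies that two adjacent positions are never joined by both $\pi$ and $\pi'$.

Inside a given hull, choose a common block whose hull is minimal. If this block is an interval then it is a singleton, hence a defect. Otherwise it has a gap. The components in this gap consist of closed blocks and are not common blocks, so they contain defects.

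For a noncrossing partition with $j$ blocks, at most $2j-2$ pairs of adjacent positions lie in different blocks. Thus $\pi$ and $\pi'$ have together at least $k/2$ blocks. At most $k/10$ of these are open, and at most $d$ are defects of the second kind.

Each of the others is closed, and is a whole component. If it is not common, it contains an open block or a defect of the other pattern, and this happens at most $k/10+d$ times. There remain at least $3k/10-2d$ blocks, in which each common block is counted twice.
\end{proof}

\begin{prop}
For $N$ large enough, independently of $k$, the following holds. If $\beta_j(m)\leq n^{4-j/100}$ for all $j<k$, then any operator vector $\eta$ on $V^{\otimes k}$ satisfies
$$|w_m\Pi_kv'Q'_{\pi'}M\eta|\leq32^{-k}|\eta|.$$
\end{prop}

\begin{proof}
If $d\geq10^{-4}k$, this follows from Lemma 2.1(i) and the bound for $\|M\|$. So we can assume $M\neq0$ and $1\leq d<10^{-4}k$.

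By Lemma 5.2 there are at least $k/10$ common blocks not containing the position $1$. Let $I_1,\ldots,I_s$ be the maximal ones among their hulls. These intervals are disjoint, and
$$|I_i|<k,\qquad\sum|I_i|\geq k/10,\qquad s\leq d.$$

We expand $Q'_{\pi'}$ by (P2), and each $M_{I_i}$ by its singular value decomposition. The matrix $v'$ acts trivially on words of value $1$. Also, $\Pi_k$ absorbs the projections onto the spaces $H_{|I_i|}$. Thus $\Pi_kv'Q'_{\pi'}M\eta$ is a linear combination of vectors
$$\Pi_k(\xi_1\otimes\cdots\otimes\xi_s\otimes\eta')$$
with $\xi_i\in H_{|I_i|}$ scalar vectors of norm at most $1$. Here $\eta'$ is obtained from $\eta$ by applying a scalar contraction and then $v'$, so $|\eta'|\leq|\eta|$. By Lemma 5.1, the absolute values of the coefficients have sum at most $n^s4^kn^{2d}$.

Since $\Pi_k$ commutes with $w_m^{\otimes k}$, Lemma 2.1 bounds the left term in the statement by
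$$4^kn^{3d}\prod_i\beta_{|I_i|}(m)\,|\eta|\leq4^kn^{7d-k/1000}|\eta|\leq\big(4n^{-3/10000}\big)^k|\eta|.$$

This gives the result.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
We use induction on $k$, starting with $\beta_0=1$. Choose $m\geq1$ such that $\beta_j(m)\leq n^{4-j/100}$ for all $j<k$.

Let $P$ be the sum of the $Q_\pi$ over short patterns, and define $P'$ similarly. The projection $P$ commutes with $v^{\otimes k}$. It selects words according to their value only, so it is a sum of Fourier coefficients of $v^{\otimes k}$, and commutes with $\Pi_k$ as well. For $\zeta$ admissible we have
$$w\zeta=v'(1-P')v\zeta+P'v'v(1-P)\zeta+v'P'Pv\zeta.$$

We apply $w_m$ to this equality. The first matrix to act is a copy of $v$, and $v\zeta$ is admissible. So by Proposition 4.1 each of the first two terms contributes at most $64^kn^{4-k/80}$.

The vectors $Pv\zeta$ and $v'P'Pv\zeta$ have values in $H_k$, where $Q'_{\pi'}=Q'_{\pi'}RE'$. Thus
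$$v'P'Pv\zeta=\sum_{\pi,\pi'\ \mathrm{short}}\Pi_kv'Q'_{\pi'}M\,(Q_\pi v\zeta),$$
with $M$ depending on $\pi,\pi'$. There are at most $16^k$ terms, and Proposition 5.1 gives
$$|w_mw\zeta|\leq2\cdot64^kn^{4-k/80}+\frac12|\zeta|.$$

Take $\zeta=w_j\xi$, then the supremum over $\xi$, and let $j\to\infty$. We get $\beta_k\leq4\cdot64^kn^{4-k/80}$. This is smaller than $n^{4-k/100}$ as soon as $n^{1/400}>256$.
\end{proof}

\section{The norm formula}

We fix $N_0$ such that Theorem 2.1 holds for $N\geq N_0$.

\begin{theo}
For $N\geq N_0$ the shuffle converges strongly. In particular we have
$$\|x\|_r=\lim_{m\to\infty}\|\rho_m(x)\|$$
for any $x\in A$.
\end{theo}

Consider the following $C^*$-seminorms, where $\sigma$ ranges over all representations of $A$.
$$\|x\|_{(m)}=\sup_\sigma\|(\sigma\otimes\rho_m)\Delta(x)\|$$

They decrease with $m$, by coassociativity, and taking for $\sigma$ the counit gives $\|\rho_m(x)\|\leq\|x\|_{(m)}$. Let $\|x\|_*$ be their limit, and let $\sigma_*$ be a representation with $\|\sigma_*(x)\|=\|x\|_*$. We apply (F4) to representations realising $\|\cdot\|_{(j)}$, with $j\to\infty$ and $C=C_m$. This gives, for any $m$,
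\begin{equation}\label{idem}
\|x\|_*\leq\|(\sigma_*\otimes\rho_m)\Delta(x)\|.
\end{equation}

We need also the Fourier algebra norm. Let $u^k$ be the restriction of $u^{\otimes k}$ to $H_k$. For $x=\sum_k\Tr(\hat x_ku^k)$, let $\|x\|_1$ be the sum of the trace norms of the matrices $\hat x_k$.

The coefficients $u_{\eta\xi}=\sum\overline{\eta_a}\,(u^{\otimes j})_{ab}\,\xi_b$ satisfy $\|u_{\eta\xi}\|_1\leq\|\eta\|\|\xi\|$, as one sees by decomposing $u^{\otimes j}$ into irreducibles. It follows that $\|\cdot\|_1$ is submultiplicative and $*$-invariant, and it dominates all $C^*$-seminorms. The orthogonality relations give
\begin{equation}\label{l1}
\|x\|_1\leq N^k\|x\|_2\qquad(x\in A_k).
\end{equation}

Call $\theta\in(0,1]$ an exponent if there is a polynomial $p$, with positive coefficients, such that
$$\|x\|_*\leq p(\deg x)\,\|x\|_1^\theta\,\|x\|_2^{1-\theta}$$
for all $x\in A$. For instance $1$ is an exponent.

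\begin{lemm}
If $\theta$ is an exponent, then so is $199\,\theta/200$.
\end{lemm}

\begin{proof}
Let $x\in A_k$ and $z=(x^*x)^j$. For a state $\varphi$ of $C_m$ we put $z_\varphi=(\id\otimes\varphi\rho_m)\Delta(z)$. The map $z\mapsto z_\varphi$ is unital, completely positive and preserves $h$, so
$$\|z_\varphi\|_2\leq\|z\|_2\leq\|x\|_r^{2j}.$$

Both $x$ and $x^*$ are combinations of coefficients $u_{\eta\xi}$ with $\eta,\xi\in H_k$ unit vectors, of total weight $\|x\|_1$. A product of $2j$ such coefficients is of the form $u_{\eta\xi}$ with $\|\eta\|=1$ and $\xi=\xi_1\otimes\cdots\otimes\xi_{2j}$. The above map replaces here $\xi$ by $(\id\otimes\varphi)(w_m\xi)$. By \eqref{oh} and Lemma 2.1(ii) this vector has norm at most $\beta_k(m)^{2j}$. Thus
$$\|z_\varphi\|_1\leq(\beta_k(m)\|x\|_1)^{2j}.$$

For any vector state $\omega$ of $\sigma_*$, our assumption now gives
$$(\omega\otimes\varphi\rho_m)\Delta(z)=\omega(z_\varphi)\leq p(2jk)\,(\beta_k(m)\|x\|_1)^{2j\theta}\,\|x\|_r^{2j(1-\theta)}.$$

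For a positive operator $T$ and a total set of unit vectors $\psi$ we have $\|T\|=\sup_\psi\lim_j\langle T^j\psi,\psi\rangle^{1/j}$. We use this with product vectors. Together with \eqref{idem}, and with $m\to\infty$, we obtain
$$\|x\|_*\leq(\beta_k\|x\|_1)^\theta\,\|x\|_r^{1-\theta}.$$

By Theorem 2.1 and \eqref{l1}, for $x\neq0$ we have
$$\beta_k\leq n^4N^{-k/200}\leq n^4\big(\|x\|_2/\|x\|_1\big)^{1/200}.$$

Using (F2) we get the required inequality on $A_k$. A general element is the sum of at most $\deg x+1$ homogeneous components, whose norms $\|\cdot\|_1,\|\cdot\|_2$ are at most those of $x$. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 6.1]
Let $\theta$ be an exponent. Applying its defining inequality to $(x^*x)^j$ and taking roots, we get
$$\|x\|_*\leq\|x\|_1^\theta\,\|x\|_r^{1-\theta}.$$

By Lemma 6.1 we can let $\theta\to0$. Thus $\limsup\|\rho_m(x)\|\leq\|x\|_r$.

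It follows that along any free ultrafilter the $\rho_m$ define a unital morphism from $C_r(S_N^+)$ to the $C^*$-ultraproduct of the $C_m$. By (F2) this morphism is isometric and preserves the trace. So norms and traces converge.
\end{proof}

\section{Matrix models}

\begin{theo}
$S_N^+$ has a strong matrix model for any $N\geq N_0$.
\end{theo}

\begin{proof}
Fix a finite set $F\subset A$ and $\varepsilon>0$. By Theorem 6.1 there is $m$ such that $\|\rho_m(x)\|<\|x\|_r+\varepsilon$ for $x\in F$.

The morphism $\rho_m$ takes values in the algebraic tensor product of $2m$ group algebras. We replace these one at a time by matrix algebras, using (F3). At each step the other factors form an exact algebra, so by (F4) the strict inequalities can be preserved.

Letting $F$ increase and $\varepsilon\to0$, we get finite dimensional representations $\sigma_j$ with $\limsup\|\sigma_j(x)\|\leq\|x\|_r$ for all $x$. As before, (F2) shows that they converge strongly.
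\end{proof}

In particular the eigenvalue distribution of the character $\sum u_{ii}$ in these models tends to the free Poisson law, and its spectrum tends to $[0,4]$. The universal norm of the character is $N$.

Strong matrix models pass to matrix algebras over $B$, and to $*$-subalgebras. A subalgebra may have a different unit, in which case we compress and renormalise the trace. This gives the rest of the theorem in the introduction.

\begin{coro}
The following quantum groups have strong matrix models.

(i) The quantum automorphism group of any $C^*$-algebra of finite dimension $N\geq N_0$, with its canonical trace.

(ii) $O_N^+$ and $U_N^+$, for $N^2\geq N_0$.
\end{coro}

\begin{proof}
(i) By Theorem A in \cite{behy}, the corresponding Hopf $*$-algebra has a trace preserving embedding into a matrix algebra over that of $S_N^+$.

(ii) Let $B$ be the Hopf $*$-algebra of $O_N^+$, with fundamental matrix $o$. Its even part $B_0$ corresponds to the quantum automorphism group of $M_N(\C)$, see \cite{ba2}. Let $\mathbb E:B\to B_0$ be the projection, and put $b_0=1$ and $b_j=o_{1j}$. We have $\sum b_j\mathbb E(b_jx)=x$, so the formula
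$$x\mapsto\big(\mathbb E(b_ixb_j)\big)_{i,j}$$
defines a $*$-morphism $B\to M_{N+1}(B_0)$. It preserves the trace up to a constant, because $\sum b_j^2=2$. Thus (i) applies.

By \cite{ba1} the algebra of $U_N^+$, with its Haar trace, is generated by the elements $zo_{ij}$, where $z$ is a Haar unitary free from $B$. We conclude by (F3).
\end{proof}

Thus all these reduced $C^*$-algebras embed into algebras of the form $\prod M_{d_m}/\bigoplus M_{d_m}$. That is, they are MF.

Consider finally the free wreath product $B*_wA(X_N)$ of \cite{bi}, \cite{bb}. This is generated by $u$ and by $N$ copies of $B$, the $i$-th copy commuting with the $i$-th row of $u$.

\begin{coro}
If a quantum permutation algebra $B$ has a strong matrix model, then so does $B*_wA(X_N)$, for $N\geq N_0$.
\end{coro}

\begin{proof}
By \cite{ft} the reduced algebra, with its Haar trace, is obtained from $C_r(S_N^+)$ by $N$ reduced free products with $B_r\otimes\C^N$, amalgamated over the rows of $u$. Equivalently, for each $p=u_{ij}$ in turn we adjoin to the algebra $D$ already constructed a copy of $B$ with unit $p$, free from $pDp$.

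Assume that $D$ has a strong matrix model. Reduced free products preserve strong convergence (\cite{sk}), and a free product of two matrix algebras has a strong matrix model by (F3). So after amplification we can let $B$ act on the range of $p$, in such a way that the corner $pDp*B$ converges strongly.

Since $C_r(S_N^+)$ is simple, it contains finitely many elements $x_i$ with $\sum x_ipx_i^*=1$. The norm and the trace of any $x$ are then determined by the matrix $(px_i^*xx_jp)$, both in the new reduced algebra and in an ultraproduct of the models. Thus the whole new algebra converges strongly.
\end{proof}

By Theorems 6.1 and 7.1 of \cite{bb}, this applies to free products of simplices having at least $N_0$ vertices each. It applies as well to the disjoint union of $N\geq N_0$ copies of a connected graph $X$, whenever $A(X)$ has a strong matrix model.

The size of $N$ is needed only for Theorem 2.1. For $N\geq8$, the argument in section 6 works as soon as the numbers $\beta_k$ decay exponentially, at any rate.

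\begin{thebibliography}{99}

\bibitem{ba1} T. Banica, Le groupe quantique compact libre $U(n)$, Comm. Math. Phys. 190 (1997).

\bibitem{ba2} T. Banica, Symmetries of a generic coaction, Math. Ann. 314 (1999).

\bibitem{bb} T. Banica and J. Bichon, Free product formulae for quantum permutation groups, J. Inst. Math. Jussieu 6 (2007).

\bibitem{bc} T. Banica and B. Collins, Integration over the Pauli quantum group, J. Geom. Phys. 58 (2008).

\bibitem{bfs} T. Banica, U. Franz and A. Skalski, Idempotent states and the inner linearity property, Bull. Pol. Acad. Sci. Math. 60 (2012).

\bibitem{bn} T. Banica and I. Nechita, Flat matrix models for quantum permutation groups, Adv. Appl. Math. 83 (2017).

\bibitem{bi} J. Bichon, Free wreath product by the quantum permutation group, Algebr. Represent. Theory 7 (2004).

\bibitem{br} M. Brannan, Reduced operator algebras of trace-preserving quantum automorphism groups, Doc. Math. 18 (2013).

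\bibitem{bcf} M. Brannan, A. Chirvasitu and A. Freslon, Topological generation and matrix models for quantum reflection groups, Adv. Math. 363 (2020).

\bibitem{bcv} M. Brannan, B. Collins and R. Vergnioux, The Connes embedding property for quantum group von Neumann algebras, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{behy} M. Brannan, F. Elzinga, S. Harris and M. Yamashita, Crossed product equivalence of quantum automorphism groups of finite dimensional $C^*$-algebras, arXiv:2202.04714.

\bibitem{bo} N. Brown and N. Ozawa, $C^*$-algebras and finite-dimensional approximations, Amer. Math. Soc. (2008).

\bibitem{bu} A. Buchholz, Norm of convolution by operator-valued functions on free groups, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{cc} M. Caspers and E. Chen, Strongly convergent matrix models for $q$-Gaussian algebras, arXiv:2607.15100.

\bibitem{ch} A. Chirvasitu, Residually finite quantum group algebras, J. Funct. Anal. 268 (2015).

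\bibitem{cm} B. Collins and C. Male, The strong asymptotic freeness of Haar and deterministic matrices, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{chh} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, J. Reine Angew. Math. 387 (1988).

\bibitem{ft} P. Fima and A. Troupel, Operator algebras of free wreath products, Adv. Math. 441 (2024).

\bibitem{gkmp} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor and G. Patchell, A new source of purely finite matricial fields, arXiv:2603.24502.

\bibitem{ht} U. Haagerup and S. Thorbj\o rnsen, A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group, Ann. of Math. 162 (2005).

\bibitem{ha} J. H\aa stad, The square lattice shuffle, Random Structures Algorithms 29 (2006).

\bibitem{lm} L. Louder and M. Magee, Strongly convergent unitary representations of limit groups, J. Funct. Anal. 288 (2025).

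\bibitem{mt} M. Magee and J. Thomas, Strongly convergent unitary representations of right-angled Artin groups, arXiv:2308.00863.

\bibitem{pi} G. Pisier, The operator Hilbert space $OH$, complex interpolation and tensor norms, Mem. Amer. Math. Soc. 122 (1996).

\bibitem{rx} \'E. Ricard and Q. Xu, Khintchine type inequalities for reduced free products and applications, J. Reine Angew. Math. 599 (2006).

\bibitem{sw} E. Samei and M. Wiersma, Exotic $C^*$-algebras of geometric groups, J. Funct. Anal. 286 (2024).

\bibitem{sk} P. Skoufranis, On a notion of exactness for reduced free products of $C^*$-algebras, J. Reine Angew. Math. 700 (2015).

\bibitem{wa} S. Wang, Quantum symmetry groups of finite spaces, Comm. Math. Phys. 195 (1998).

\end{thebibliography}

\end{document}
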